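\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\E}{\operatorname{E}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\x}{\mathbf x}
\newcommand{\Sing}{\mathfrak S}
\newcommand{\sh}{\mathsf h}
\newcommand{\se}{\mathsf e}
\newcommand{\spow}{\mathsf p}
\newcommand{\VV}{\mathcal V}
\newcommand{\KK}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}

\begin{document}

\title[Locally repeated values over a fixed field]{Locally repeated values of arithmetic functions over a fixed finite field}
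\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rudnick found the probability that $r$ shifts of a random polynomial of degree $n$ over $\fq$ have the same number of prime factors, or the same totient, when first $q\to\infty$ and then $n\to\infty$. We estimate these probabilities with $q$ fixed. For the number of prime factors and for the divisor functions we prove the expected formula with relative error $O(e^{-q^\kappa}+\log\log n/\log n)$, uniformly in $q$, $n$ and the shifts. For the totient we prove an asymptotic formula as $n\to\infty$, for every $q\ge q_0(r)$.
\end{abstract}

\maketitle

\section{Introduction}

How often does an arithmetic function take the same value at several nearby arguments? Rudnick \cite{R} asked this for polynomials of degree $n$ over $\fq$, and answered it in the iterated limit in which $q$ tends to infinity first. The regime that corresponds to the integers is the opposite one, where the field is fixed and the degree grows. We give estimates that are valid in this regime, for any number of shifts and in every characteristic.

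\subsection{The problem of Erd\H os and Mirsky}
Heath-Brown \cite{HB} answered a question of Erd\H os and Mirsky by showing that $d(n)=d(n+1)$ infinitely often. For the related equation $\omega(n)=\omega(n+1)$, Erd\H os, Pomerance and S\'ark\"ozy predicted that the number of solutions up to $x$ is asymptotic to $x/(2\sqrt{\pi\log\log x})$, and proved an upper bound of this order \cite{EPS}. Tao and Ter\"av\"ainen \cite{TT} recently established the prediction for all $x$ outside a set of logarithmic density zero. They also treated $\Omega$ and $d$; for $d$ there is an additional arithmetic factor. Their method is specific to two shifts.

\subsection{The Euler totient function}
For even $k$, Graham, Holt and Pomerance \cite{GHP} conjectured that $\varphi(n)=\varphi(n+k)$ has $\sim A(k)x/(\log x)^2$ solutions up to $x$. The constant $A(k)$ is a sum of singular series, one for each family of prime pairs that produces solutions.

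\subsection{Erd\H os and Mirsky over $\fq[T]$}
Fix $r\ge2$. Implied constants depend only on $r$ unless we say otherwise. Let $M_n$ be the set of monic polynomials of degree $n$ in $\fq[T]$. For distinct $a_1,\dots,a_r\in\fq[T]$ of degree $<n$, put
$$S_\alpha(\vec a;n,q)=\#\{f\in M_n:\alpha(f+a_1)=\dots=\alpha(f+a_r)\}.$$
The main theorem of \cite{R} says that for $\alpha=\omega$, $\Omega$ or $d_k$ $(k\ge2)$,
\begin{equation}\label{eq:R}
\lim_{q\to\infty}\frac{S_\alpha(\vec a;n,q)}{q^n}\sim\frac{c_r}{(\log n)^{(r-1)/2}}\quad(n\to\infty),\qquad c_r=\frac1{(2\pi)^{(r-1)/2}\sqrt r}.
\end{equation}
Its proof rests on the Chebotarev theorem for the group $S_n^r$, where the implied constants grow like a power of $n!$; see the discussion in \cite{GS}.

To describe the effect of small primes, let $\x$ be a Haar random element of the profinite completion of $\fq[T]$. Set $\theta_\omega=\theta_\Omega=1$. Let $\theta_{d_k}=\theta_{d_k}(\vec a,q)$ be the probability that the $r$ numbers
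$$\prod_P d_k\big(P^{\ord_P(\x+a_j)}\big)\,k^{-\ord_P(\x+a_j)},\qquad 1\le j\le r,$$
agree up to integer powers of $k$. Here $P$ runs over the primes (monic irreducibles). Only primes with $P^2\mid\x+a_j$ contribute, so the products are almost surely finite and $\theta_{d_k}=1+O(1/q)$. This is the analogue of the factor in \cite{TT}.

\begin{theorem}\label{thm:main}
There is $\kappa=\kappa(r)>0$ with the following property. Let $\alpha=\omega$, $\Omega$ or $d_k$. For every prime power $q$, every $n\ge3$ and all distinct $a_1,\dots,a_r\in\fq[T]$ of degree $<n$,
$$\frac{S_\alpha(\vec a;n,q)}{q^n}=\frac{c_r}{(\log n)^{(r-1)/2}}\left(\theta_\alpha+O\Big(e^{-q^\kappa}+\frac{\log\log n}{\log n}\Big)\right).$$
\end{theorem}

Thus the asymptotic in \eqref{eq:R} holds when $q$ and $n$ tend to infinity in any manner, however slowly $q$ grows. For each fixed $q\ge q_0(r)$ we obtain the conjectured order of magnitude for all large $n$, and the conjectured constant to within $O(e^{-q^\kappa})$. For every $q$ we obtain an upper bound of the conjectured order. One expects that the term $e^{-q^\kappa}$ can be deleted. We do not prove this; see \S\ref{sec:disc}.

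\subsection{Repeated values of $\varphi$ over $\fq[T]$}
For the totient, \cite{R} shows that $\lim_{q\to\infty}q^{-n}S_\varphi(\vec a;n,q)\sim A_r/n^r$ for a constant $A_r$. Here we get an exact asymptotic over a fixed field, which is the analogue of the conjecture of Graham, Holt and Pomerance for $r$ shifts. Write $|f|=q^{\deg f}$, and for monic $u_1,\dots,u_r$ define
$$\Sing(\vec u)=\prod_P\Big(1-\frac1{|P|}\Big)^{-r}\Prob\big\{\ord_P(\x+a_j)=\ord_Pu_j\text{ for all }j\big\}.$$

\begin{theorem}\label{thm:phi}
There is $q_0(r)$ such that for each fixed $q\ge q_0(r)$ and fixed distinct $a_1,\dots,a_r\in\fq[T]$,
$$\frac{S_\varphi(\vec a;n,q)}{q^n}\sim\frac{A(\vec a,q)}{n^r}\quad(n\to\infty),\qquad A(\vec a,q)=\sum_{\substack{\deg u_1=\dots=\deg u_r\\ \varphi(u_1)=\dots=\varphi(u_r)}}\Sing(\vec u).$$
The series converges and its sum is positive.
\end{theorem}

\subsection{Independence of cycle structures}
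The cycle structure $\lambda(f)$ is the partition of $\deg f$ formed by the degrees of the prime factors of $f$, with multiplicity. If a partition $\lambda$ has $\lambda_d$ parts equal to $d$, let $\omega(\lambda)=\sum_d\lambda_d$, and let $p(\lambda)=\prod_d(d^{\lambda_d}\lambda_d!)^{-1}$ be the proportion of permutations with cycle structure $\lambda$. A polynomial is \emph{$y$-smooth} if its prime factors have degree $\le y$. Throughout,
$$\eta=\frac1{48r^2}.$$
The following result replaces the large $q$ independence theorem of \cite{ABSR}, on which \cite{R} is based.

\begin{theorem}\label{thm:indep}
There are $\kappa_0\in(0,1]$ and $n_0$, depending only on $r$, such that the following holds. Let $n\ge n_0$, $\eta^{-1}\le K\le\min(q^{\kappa_0},n^{1/3})$ and $y=n/K$. Let $a_1,\dots,a_r$ be distinct and of degree $<n$. Let $u_1,\dots,u_r$ be monic, $y$-smooth and of degree $\le\eta n$, and let $\lambda^{(j)}\vdash n-\deg u_j$ have all parts $>y$. Then
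\begin{multline*}
\Prob\big\{f\in M_n: f+a_j=u_jv_j\text{ with }\lambda(v_j)=\lambda^{(j)}\text{ for all }j\big\}\\
=\Sing(\vec u)\,p(\lambda^{(1)})\cdots p(\lambda^{(r)})\big(1+O(q^{-y/3})\big).
\end{multline*}
\end{theorem}

The closest earlier results concern prime pairs, that is $r=2$, $u_j=1$ and partitions with one part. They are due to Sawin and Shusterman \cite{SS} when $q$ is a large enough power of an odd prime, and to Gou, Wang and Xu \cite{GWX} for all odd $q>10^{200}$. We do not use these results.

We deduce Theorems \ref{thm:main} and \ref{thm:phi} from Theorem \ref{thm:indep} in \S\ref{sec:EM} and \S\ref{sec:phi}. Theorem \ref{thm:indep} is then proved in two steps: a reduction to a cancellation estimate in \S\ref{sec:indep}, and a vanishing theorem for cohomology in \S\ref{sec:coh}. The translation of factorization statistics into the $S_n$-action on the cohomology of a variety of roots follows Hast and Matei \cite{HM} and Sawin \cite{Sa}, who used vanishing cycles in that setting. Our vanishing argument rescales $T$ so that the shifts tend to zero, and then gains one cohomological degree from each isolated double root.

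\section{Erd\H os and Mirsky over a fixed field}\label{sec:EM}

\subsection{Background on polynomial arithmetic}
From now on $n$ is large in terms of $r$; for bounded $n$, Theorem \ref{thm:main} is trivial. The letter $c$ denotes positive constants depending on $r$. Put $\Delta=\prod_{i<j}(a_i-a_j)$, so that $\deg\Delta\ll n$.

The number of primes of degree $d$ is at most $q^d/d$, and equals $q^d/d+O(q^{d/2}/d)$. With $H_w=\sum_{d\le w}1/d$, Mertens' formula reads
\begin{equation}\label{eq:mertens}
\prod_{\deg P\le w}(1-|P|^{-1})^{-1}=e^{H_w}\big(1+O(q^{-w/2})\big).
\end{equation}
We replace $d_k$ by $\log d_k/\log k$. In all cases $\alpha$ is then additive, with
\begin{equation}\label{eq:alpha}
\alpha(P)=1,\qquad 0\le\alpha(Pf)-\alpha(f)\le1 .
\end{equation}

Let $\mathcal E(\vec U,z)$ be the following condition on $f$: for each $j$, $U_j$ divides $f+a_j$ and the quotient has no prime factor of degree $<z$.

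\begin{lemma}\label{lem:sieve}
If $\sum_j\deg U_j\le n/2$ and $0<z\le n$, then
$$\Prob\{f\in M_n\text{ satisfies }\mathcal E(\vec U,z)\}\ll\Prob\{\x\text{ satisfies }\mathcal E(\vec U,z)\}.$$
\end{lemma}

\begin{proof}
We may assume that the congruences $U_j\mid f+a_j$ are compatible. Their solutions are $f=Qg+f_0$, where $Q=\lcm(U_j)$, $g\in M_N$ and $N\ge n/2$. For $\deg P<z$, the polynomial $g$ must avoid $\nu(P)$ classes modulo $P$. If some $\nu(P)=|P|$ both probabilities vanish. Otherwise $\nu(P)\le r$ for all $P$.

Apply Selberg's sieve with the primes of degree $<z'=\min(z,N/4r)$. There is no remainder for moduli of degree $\le N$, so the proportion of surviving $g$ is at most $1/G$, where
$$G=\sum_{\deg D\le N/2}\ \prod_{P\mid D}\frac{\nu(P)}{|P|-\nu(P)}$$
and $D$ runs over squarefree products of these primes. Form a random $D$ by including each of these primes independently with probability $\nu(P)/|P|$. Its mean degree is at most $rz'\le N/4$, so
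$$G\prod_{\deg P<z'}\big(1-\nu(P)/|P|\big)=\Prob\{\deg D\le N/2\}\ge\tfrac12.$$
Finally, the product of $1-\nu(P)/|P|$ over $z'\le\deg P<z$ is $\gg1$.
\end{proof}

\subsection{Polynomials with a large smooth part}
Call $f\in M_n$ \emph{$K$-exceptional} if for some $j$ the $(n/K)$-smooth part of $f+a_j$ has degree $>\eta n$. These are the polynomials that Theorem \ref{thm:indep} does not cover. We bound their contribution by the splitting method of Erd\H os and Shiu \cite{Sh}.

\begin{lemma}\label{lem:exc}
For $1\le K\le n$, the probability that $f$ is $K$-exceptional is $O(e^{-cK})$. The probability that in addition $\alpha(f+a_1)=\dots=\alpha(f+a_r)$ is $O(e^{-cK}(\log n)^{-(r-1)/2})$.
\end{lemma}

\begin{proof}
Let $f$ be exceptional. List the prime factors of all the $f+a_j$, with multiplicity, in order of increasing degree. Take the longest initial segment of total degree $\le\eta n$, and let $U_j$ be the part of it that comes from $f+a_j$. The next prime has degree $\le n/K$, so its degree lies in $[n/B,2n/B)$ for some $B=2^iK$, $i\ge0$. Then $f$ satisfies $\mathcal E(\vec U,n/B)$, the prime factors of the $U_j$ have degree $<2n/B$, and
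\begin{equation}\label{eq:long}
\sum_j\deg U_j>\eta n-2n/B.
\end{equation}
Each $(f+a_j)/U_j$ has at most $B$ prime factors. So if the $\alpha(f+a_j)$ are equal, \eqref{eq:alpha} gives
\begin{equation}\label{eq:close}
|\alpha(U_j)-\alpha(U_1)|\le B\qquad(2\le j\le r).
\end{equation}

Fix $B$ and let $\beta=B/(10rn)$. On tuples $\vec U$ composed of primes of degree $<2n/B$, consider the measure
$$\sigma(\vec U)=\Prob\{\x\text{ satisfies }\mathcal E(\vec U,n/B)\}\exp\Big(\beta\sum_j\deg U_j\Big).$$
It is a product over $P$ of measures on the vectors $(\ord_PU_j)_j$. For a vector with largest entry $k$, the local probability is at most $|P|^{-k}$, and the local exponential factor is at most $\exp(rk\beta\deg P)\le e^{k/5}$. The local mass is therefore $1+O(\beta\deg P/|P|)$ when $\deg P<n/B$, where the local probabilities sum to $1$. It is $1+O(1/|P|)$ when $n/B\le\deg P<2n/B$. So $\sigma$ has total mass $O(1)$.

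Normalize $\sigma$ to a probability measure. The vector $X=(\alpha(U_j)-\alpha(U_1))_{j\ge2}$ is then a sum of independent contributions from the primes. Suppose $B\le\sqrt n$. A prime $P\nmid\Delta$ with $n^{1/4}\le\deg P<n^{1/2}$ contributes $0$ with probability $\gg1$, and each standard basis vector with probability $\gg1/|P|$. The sum of $1/|P|$ over these primes is $\gg\log n$. Hence $|\E e^{it\cdot X}|\le e^{-c|t|^2\log n}$ for $t\in[-1,1]^{r-1}$. By Esseen's concentration inequality, \eqref{eq:close} has probability
$$\ll B^{r-1}\int_{[-1/B,1/B]^{r-1}}|\E e^{it\cdot X}|\,dt\ll B^{r-1}(\log n)^{-(r-1)/2}.$$
For $B>\sqrt n$ this bound is trivial.

Under \eqref{eq:long}, the exponential factor in $\sigma$ is $\gg e^{\eta B/10r}$. By Lemma \ref{lem:sieve}, the contributions of $B$ to the two probabilities are therefore $O(e^{-\eta B/10r})$ and $O(B^{r-1}e^{-\eta B/10r}(\log n)^{-(r-1)/2})$. Now sum over $B$.
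\end{proof}

\subsection{Permutations without short cycles}
Put
$$w=\lceil6\log n\rceil,\qquad L=\log n-H_w,$$
so that $q^w\ge n^4$ and $L=\log n+O(\log\log n)$. Let $\pi_N(k)$ be $e^{H_w}$ times the sum of $p(\lambda)$ over partitions $\lambda\vdash N$ with $k$ parts, all $>w$. The next lemma adapts the computation in \cite[\S4]{R}.

\begin{lemma}\label{lem:perm}
Let $N,N_1,\dots,N_r\in[n-\sqrt n,n]$. Then $\sum_k\pi_N(k)=1+O(n^{-1/3})$ and $\pi_N(k)\ll L^{-1/2}$. For $\nu\in\mathbb Z^r$,
$$\sum_k\prod_{j=1}^r\pi_{N_j}(k-\nu_j)=\frac{c_r}{L^{(r-1)/2}}\Big(1+O\Big(\frac{1+|\nu|^2}L\Big)\Big).$$
\end{lemma}

\begin{proof}
Let $z=e^{it}$. Then $\sum_k\pi_N(k)z^k$ is $e^{H_w}$ times the coefficient of $X^N$ in $(1-X)^{-z}\exp(-z\sum_{d\le w}X^d/d)$. The coefficients $b_i$ of the second factor satisfy $\sum_i|b_i|e^{i/w}\le e^{3H_w}\ll w^3$, so those with $i>\sqrt n$ are negligible. The coefficients of the first factor have modulus $\le1$, and in degree $n+O(\sqrt n)$ they equal $n^{z-1}/\Gamma(z)+O(n^{-1/2})$. Thus
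$$\sum_k\pi_N(k)e^{ikt}=g_L(t)+O(n^{-1/3}),\qquad g_L(t)=\frac{e^{L(e^{it}-1)}}{\Gamma(e^{it})}.$$
Taking $t=0$ gives the first claim, and Fourier inversion gives the second. Up to $O(n^{-1/3})$, the last sum equals
$$\frac1{(2\pi)^{r-1}}\int_{[-\pi,\pi]^{r-1}}\prod_{j=1}^rg_L(t_j)e^{i\nu_jt_j}\,dt_1\cdots dt_{r-1},\qquad t_r=-t_1-\dots-t_{r-1}.$$
The region $|t|>L^{-2/5}$ contributes $O(e^{-cL^{1/5}})$. In the remaining region the integrand has modulus $e^{-L|t|^2/2}(1+O(|t|^2+L|t|^4))$ and argument $O((1+|\nu|)|t|+L|t|^3)$, where $|t|^2=\sum_{j\le r}t_j^2$. Take real parts and integrate. As a form in $t_1,\dots,t_{r-1}$, $|t|^2$ has determinant $r$, which gives the constant $c_r$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
If $q^{\kappa_0}<\eta^{-1}$, then $q$ is bounded and the theorem asserts only an upper bound. This follows from Lemma \ref{lem:exc}, since every $f$ is $1$-exceptional. Otherwise take $K=\min(q^{\kappa_0},n^{1/3})$ and $y=n/K$.

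A \emph{pattern} $(\vec u,\vec\lambda)$ consists of monic $w$-smooth polynomials $u_j$ of degree $\le\sqrt n$, and partitions $\lambda^{(j)}\vdash n-\deg u_j$ with all parts $>w$. We say that $f$ has this pattern if $f+a_j=u_jv_j$ with $\lambda(v_j)=\lambda^{(j)}$ for all $j$. Call the pattern \emph{exceptional} if, for some $j$, $\deg u_j$ and the parts $\le y$ of $\lambda^{(j)}$ add up to more than $\eta n$. Call it \emph{balanced} if $\alpha(u_j)+\omega(\lambda^{(j)})$ is independent of $j$. Let $\mathbf u_j$ be the $w$-smooth part of $\x+a_j$, and give the pattern the weight
$$\wt(\vec u,\vec\lambda)=\Prob\{\mathbf u_j=u_j\text{ for all }j\}\prod_{j=1}^re^{H_w}p(\lambda^{(j)}).$$

The $w$-smooth parts of $f+a_j$ and of $\x+a_j$ have mean degree $\le2w$, so their degrees exceed $\sqrt n$ with probability $O(n^{-1/3})$. Call a prime of degree $>w$ \emph{bad} for $f$ if its square divides some $f+a_j$, or if it divides both $\Delta$ and some $f+a_j$. A bad prime exists with probability $O(nq^{-w})=O(1/n)$. If there is none and $f$ has a pattern, then the $\alpha(f+a_j)$ are equal exactly when that pattern is balanced.

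We claim that for each non-exceptional pattern,
\begin{equation}\label{eq:pattern}
\Prob\{f\text{ has this pattern and no bad prime of degree}\le y\}=\big(1+O(\tfrac1n)\big)\wt(\vec u,\vec\lambda).
\end{equation}
Let $u_j'$ be the part of $f+a_j$ composed of primes with degree in $(w,y]$. It has a prescribed cycle structure $\lambda'^{(j)}$, and $u_1'\cdots u_r'$ is squarefree and coprime to $\Delta$. For each choice of the $u'_j$, apply Theorem \ref{thm:indep} to the tuple $(u_ju_j')_j$. In its singular series, the factor at a prime of degree $>w$ is $|P|^{-1}(1+O(|P|^{-1}))$ if $P$ divides some $u'_j$. It is $1+O(|P|^{-1})$ if $P\mid\Delta$, and $1+O(|P|^{-2})$ otherwise. By \eqref{eq:mertens}, the singular series is
$$\big(1+O(\tfrac1n)\big)\Prob\{\mathbf u_j=u_j\text{ for all }j\}\,e^{rH_w}\prod_j|u_j'|^{-1}.$$
To count the tuples $(u_j')$, choose their $O(n)$ prime factors in turn. A prime of degree $d>w$ can be chosen in $(q^d/d)(1+O(n^{-2}))$ ways. So the sum of $\prod_j|u'_j|^{-1}$ is $(1+O(1/n))\prod_jp(\lambda'^{(j)})$. Since $p$ is multiplicative over partitions with no part size in common, \eqref{eq:pattern} follows.

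Put $\varepsilon=e^{-cK}+n^{-1/4}$. By \eqref{eq:pattern} and Lemma \ref{lem:exc},
\begin{equation}\label{eq:model}
\frac{S_\alpha(\vec a;n,q)}{q^n}=\sum_{\substack{\text{balanced}\\ \text{non-exceptional}}}\wt(\vec u,\vec\lambda)+O(\varepsilon L^{-(r-1)/2}).
\end{equation}
For the same reasons, the non-exceptional patterns have total weight $1+O(\varepsilon)$. By Lemma \ref{lem:perm}, so do all patterns together. Hence the exceptional patterns have total weight $O(\varepsilon)$. Suppose that a pattern is exceptional on account of the index $j$, and fix $\vec u$ and $\lambda^{(j)}$. Being balanced then prescribes $\omega(\lambda^{(i)})$ for each $i\ne j$, which by Lemma \ref{lem:perm} gains a factor $O(L^{-(r-1)/2})$. So we may extend the sum in \eqref{eq:model} to all balanced patterns.

Let $\nu_j=\alpha(\mathbf u_j)-\alpha(\mathbf u_1)$. A tuple $\vec u$ belongs to a balanced pattern only if the corresponding $\nu_j$ are all integers. This event has probability $\theta_\alpha+O(q^{-w})$. Each $\nu_j$ is a sum over $\deg P\le w$ of independent variables with mean $0$ and variance $O(1/|P|)$, so $\E|\nu|^2\ll\log\log n$. By Lemma \ref{lem:perm}, the total weight of the balanced patterns is
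$$\frac{c_r}{L^{(r-1)/2}}\Big(\theta_\alpha+O\Big(\frac{\log\log n}{\log n}\Big)\Big).$$
This proves the theorem with $\kappa=\kappa_0/2$. \qed

\subsection{Discussion}\label{sec:disc}
The term $e^{-q^\kappa}$ comes only from the restriction $K\le q^{\kappa_0}$ in Theorem \ref{thm:indep}. A polynomial of degree $n$ has about $K^n$ factorizations over $\overline{\mathbb F}_q$ into $K$ factors of equal degree. Our Betti number bounds are accordingly of size $K^{O(n)}$, and they have to be absorbed by a saving of $q^{-cn}$. For fixed $q$, the polynomials with a large smooth part are therefore only bounded from above, and an exact asymptotic for them would need a further idea. For $\varphi$ they are negligible, as we show next.

\section{Coincidences of shifted values of $\varphi$}\label{sec:phi}

In this section implied constants may depend on $q$ and $\vec a$. Take $K=\eta^{-1}$, so that $y=\eta n$, and assume $q^{\kappa_0}\ge K$. In particular $q\ge48r^2$.

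\subsection{Two lemmas}
Let $\rad f$ be the product of the distinct primes dividing $f$. The use of Zsigmondy's theorem below is known; compare \cite{Me,LS}.

\begin{lemma}\label{lem:zs}
Let $q\ge4$ and $\deg f=\deg g$. Then $\varphi(f)=\varphi(g)$ if and only if $\lambda(\rad f)=\lambda(\rad g)$.
\end{lemma}

\begin{proof}
If $\lambda=\lambda(\rad f)$, then $\varphi(f)=|f|\prod_d(1-q^{-d})^{\lambda_d}$. So it suffices to show that the numbers $q^d-1$ are multiplicatively independent. By Zsigmondy's theorem, for $d\ge3$ the number $q^d-1$ has a prime factor that divides no earlier term. A relation between $q-1$ and $q+1$ would make both of them powers of $2$, which is impossible for $q\ge4$.
\end{proof}

\begin{lemma}\label{lem:W}
For $C\ge1$ and $m\ge1$, we have $\sum_{\lambda\vdash m}C^{\omega(\lambda)}p(\lambda)^r\ll_Cm^{-r}$.
\end{lemma}

\begin{proof}
A partition of $m$ into $k$ parts has a part $\ge m/k$. So the sum is at most
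\[\sum_{k\ge1}\frac{C^k}{k!}\sum_{d_1+\dots+d_k=m}(d_1\cdots d_k)^{-r}\le\sum_{k\ge1}\frac{C^k}{k!}\,k\Big(\frac km\Big)^r\zeta(r)^{k-1}.\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:phi}}
Put $\psi(u)=|u|^{-1}\prod_{P\mid u}(1-|P|^{-1})^{-r}$. If the congruences $u_j\mid f+a_j$ are compatible, then $|\lcm(u_j)|\ge|\Delta|^{-1}\prod_j|u_j|$. A prime $P\nmid\Delta$ divides none of the $\x+a_j$ with probability $1-r/|P|\le(1-|P|^{-1})^r$. With \eqref{eq:mertens}, this gives
\begin{equation}\label{eq:psi}
\Sing(\vec u)\ll\prod_j\psi(u_j),\qquad\Prob\{\x\text{ satisfies }\mathcal E(\vec u,z)\}\ll z^{-r}\prod_j\psi(u_j).
\end{equation}
Since $(1-1/q)^{-r-1}\le2$, the sum of $\psi$ over all powers of the primes of degree $d$ is at most $2/d$. Hence
\begin{equation}\label{eq:psisum}
\sum_{u:\ \lambda(\rad u)=\lambda}\psi(u)\le2^{\omega(\lambda)}p(\lambda).
\end{equation}
These bounds and the two lemmas show that the series $A(\vec a,q)$ converges. Its term $\Sing(1,\dots,1)$ is positive because $q>r$.

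We first count the non-exceptional solutions $f$. Write $f+a_j=u_jv_j$, where $u_j$ is the $y$-smooth part. The $v_j$ are squarefree outside an event of probability $O(q^{-y})$. In that case, by Lemma \ref{lem:zs}, $f$ is a solution exactly when the $v_j$ have a common cycle structure $\lambda$ and $\vec u$ is one of the tuples in the series $A(\vec a,q)$. By Theorem \ref{thm:indep}, a given tuple of degree $m\le\eta n$ contributes
$$(1+o(1))\,\Sing(\vec u)\sum_{\substack{\lambda\vdash n-m\\ \text{parts}>y}}p(\lambda)^r=(1+o(1))\,\Sing(\vec u)\big((n-m)^{-r}+O(n^{1-2r})\big),$$
uniformly in $\vec u$. Indeed, the partitions with $k$ parts, $2\le k\le K$, contribute at most $n^{k-1}y^{-rk}$. By dominated convergence, the total is $(A(\vec a,q)+o(1))n^{-r}$.

Now let $f$ be an exceptional solution. We may assume that $\deg\rad(f+a_j)\ge n-\sqrt n$ for all $j$. Otherwise some $f+a_j$ has a square divisor of degree $\ge\sqrt n$, which has probability $O(q^{-\sqrt n/2})$. The radicals have a common cycle structure, whose parts $\le y$ add up to more than $\eta n/2$. Take its parts in increasing order until their sum $m$ first exceeds $\eta n/2$. They form a partition $\lambda\vdash m\le3\eta n/2$, whose largest part $z$ is at least $m/\omega(\lambda)$.

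Let $U_j$ be the product of the full powers of the corresponding primes in $f+a_j$. Then $\deg U_j\le2\eta n$ and $\lambda(\rad U_j)=\lambda$, and $f$ satisfies $\mathcal E(\vec U,z)$. By Lemma \ref{lem:sieve}, \eqref{eq:psi}, \eqref{eq:psisum} and Lemma \ref{lem:W}, these solutions have probability
$$\ll\sum_{m>\eta n/2}\ \sum_{\lambda\vdash m}\Big(\frac{\omega(\lambda)}m\Big)^r2^{r\omega(\lambda)}p(\lambda)^r\ll n^{1-2r}.$$
This is $o(n^{-r})$, as $r\ge2$. \qed

\section{Independence of cycle structures}\label{sec:indep}

In this section we deduce Theorem \ref{thm:indep} from Proposition \ref{prop:cancel}, which is proved in \S\ref{sec:coh}.

\subsection{Linear forms}
If the congruences $u_j\mid f+a_j$ are incompatible, both sides in Theorem \ref{thm:indep} vanish. Otherwise their solutions are $f=Qg+f_0$, with $Q=\lcm(u_j)$, $\deg f_0<\deg Q$ and $g\in M_N$, $N=n-\deg Q$. Then
$$v_j=L_j(g):=B_jg+C_j,\qquad B_j=Q/u_j,\quad C_j=(f_0+a_j)/u_j.$$
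A common prime factor of $B_j$ and $C_j$ would have degree $\le y$ and divide every $v_j$, and again both sides would vanish. Put $m=n/48r$ and $s=\lfloor n/6r\rfloor$. Then $N\ge n-m$, and we may assume
\begin{equation}\label{eq:forms}
\begin{gathered}
B_j\text{ monic},\quad\deg B_j\le m,\quad\deg C_j<n_j:=N+\deg B_j\le n,\\
\gcd(B_j,C_j)=1,\quad B_iC_j\ne B_jC_i\ \ (i\ne j),\quad s\ge1,\quad 3rs\le N.
\end{gathered}
\end{equation}
Let $\mathcal D=\prod_jB_j\prod_{i<j}(B_iC_j-B_jC_i)$, a nonzero polynomial of degree $O(n)$.

\subsection{Symmetric functions}
Let $\sh_d,\se_d,\spow_d$ be the complete, elementary and power sum symmetric functions \cite[Ch.~I]{Mac}. There is a ring homomorphism $\phi\mapsto F_\phi$, from symmetric functions to arithmetic functions under Dirichlet convolution, that sends $\sh_d$ to the indicator $1_{M_d}$. Comparing generating series shows that it sends $\se_d$ to $(-1)^d\mu1_{M_d}$ and $\spow_d$ to $\Lambda_d:=\Lambda1_{M_d}$, where $\mu$ and $\Lambda$ are the M\"obius and von Mangoldt functions.

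Write $\phi^+(x_1,x_2,\dots)=\phi(1,x_1,x_2,\dots)$. This is a ring homomorphism, with
$$\spow_d^+=\spow_d+1,\qquad\se_d^+=\se_d+\se_{d-1},\qquad\sh_d^+=\sh_0+\dots+\sh_d.$$

\begin{proposition}\label{prop:cancel}
Assume \eqref{eq:forms}, and let $J\ge2$. For each $j$, let $\phi_j$ be a linear combination of products of degree $n_j$, each having at most $J$ factors $\sh_d$ or $\se_d$, with coefficients whose absolute values sum to at most $H$. Suppose that some $\phi_j^+$ has no terms of degree $<s$. Then
$$\Big|q^{-N}\sum_{g\in M_N}\prod_{j=1}^rF_{\phi_j}(L_j(g))\Big|\le3H^r(24J+12)^{7rn}q^{-(s-2m)/6}.$$
\end{proposition}

\subsection{Proof of Theorem \ref{thm:indep}}
Let $d_1,\dots,d_k$ be the parts of $\lambda^{(j)}$, so that $k\le K$, and put $\phi_j=\spow_{d_1}\cdots\spow_{d_k}$. We evaluate the mean value $\mathcal M$ of $\prod_jF_{\phi_j}(L_j(g))$ over $g\in M_N$.

\emph{Truncation.} For $I\subset\{1,\dots,k\}$ write $d_I=\sum_{l\in I}d_l$. With $x_+=\max(x,0)$, define
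\begin{equation}\label{eq:gamma}
\gamma_j=\sum_I\prod_{l\in I}(\spow_{d_l}-1)\sum_{i\ge0}(s-d_I-i)_+(-1)^i\se_i .
\end{equation}
Its homogeneous components $\gamma_{j,i}$ have degree $i<s$. Put $\phi_j^\sharp=\sum_i\gamma_{j,i}\sh_{n_j-i}$. Modulo terms of degree $\ge s$,
$$\gamma_j^+=\sum_I\prod_{l\in I}\spow_{d_l}\sum_{i<s-d_I}(-1)^i\se_i\equiv\phi_j^+\sum_{i\ge0}(-1)^i\se_i .$$
Since $n_j\ge2s$, each $\sh^+_{n_j-i}$ is congruent to $\sum_{d\ge0}\sh_d$, which is the inverse of $\sum_i(-1)^i\se_i$. Hence $(\phi_j-\phi_j^\sharp)^+$ has no terms of degree $<s$.

By the identity $\spow_d=\sum_{i<d}(-1)^i(d-i)\sh_{d-i}\se_i$, the functions $\phi_j$, $\phi_j^\sharp$ and their difference have the form required in Proposition \ref{prop:cancel}, with $J=2K+2$ and $H=n^{O(K)}$. We replace $\phi_j$ by $\phi^\sharp_j$ one index at a time. Since $s-2m\ge n/8r-1$, the total error is at most $K^{O(n)}q^{-n/50r}$. This is $O(q^{-y/2})$ if $\kappa_0$ is small enough.

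On $M_{n_j}$ we have $F_{\phi_j^\sharp}(v)=\sum_{D\mid v}F_{\gamma_j}(D)$, where only divisors of degree $<s$ occur. Since $rs\le N$, we get
\begin{equation}\label{eq:typeI}
\mathcal M=\sum_{\vec D}\varrho(\vec D)\prod_jF_{\gamma_j}(D_j)+O(q^{-y/2}),
\end{equation}
where $\varrho(\vec D)=\Prob\{D_j\mid L_j(\x)\text{ for all }j\}$. The function $\varrho$ is multiplicative, and $\varrho(\vec D)\le|\lcm(D_j)|^{-1}$.

\emph{The terms with $I\ne\emptyset$.} Expand each $\gamma_j$ by \eqref{eq:gamma}, and consider a term in which some $I$ is nonempty, say for $j=1$. It contains a factor $\spow_d-1$ with $d>y$. Since $\sum_R\Lambda_d(R)=q^d$, it has the form
\begin{equation}\label{eq:Iterm}
\sum_{\deg D_j<s}b(\vec D)\sum_R\Lambda_d(R)\big(\varrho(RD_1,D_2,\dots,D_r)-q^{-d}\varrho(\vec D)\big).
\end{equation}
Here $|b(\vec D)|\le n^{O(K)}$, because the $k$-fold convolution of $\Lambda$ at $D$ is at most $(\deg D)^k$. Grouping by the least common multiple $E$, and using $\sum_{\deg E\le n}d_2(E)^r/|E|\le n^{O(1)}$, we have for each prime power $R$ of degree $d$
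$$\sum_{\vec D}\varrho(\vec D)\le n^{O(1)},\qquad\sum_{\vec D}\varrho(RD_1,D_2,\dots,D_r)\le n^{O(1)}q^{-d}.$$
So the $O(n)$ values of $R$ that are not coprime to $\mathcal D$ contribute $n^{O(K)}q^{-d}$ to \eqref{eq:Iterm}. For the other $R$, the bracket vanishes unless $R$ shares its prime with $D_2\cdots D_r$, in which case it equals $-q^{-d}\varrho(\vec D)$. There are $O(n)$ such $R$ for each $\vec D$. Altogether, the terms with some $I\neq\emptyset$ contribute $n^{O(K)}q^{-y}$.

\emph{The main term.} What remains is $\sum_{\vec D}\varrho(\vec D)\prod_j\mu(D_j)(s-\deg D_j)_+$, a correlation of truncated divisor sums of the kind studied by Goldston and Y{\i}ld{\i}r{\i}m \cite{GY}. Since $\prod_P(1-z^{\deg P}/|P|)=1-z$, it is the coefficient of $(z_1\cdots z_r)^{s-1}$ in $G(\vec z)\prod_j(1-z_j)^{-1}$, where
$$G(\vec z)=\prod_P\frac{\E\prod_j\big(1-1_{P\mid L_j(\x)}z_j^{\deg P}\big)}{\prod_j\big(1-z_j^{\deg P}/|P|\big)}.$$
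For $|z_j|\le q^{1/4r}$, the factor at $P$ is $1+O(|P|^{-3/2})$ if $P\nmid\mathcal D$, and $1+O(|P|^{-3/4})$ otherwise. By Cauchy--Schwarz, $\sum_{P\mid\mathcal D}|P|^{-3/4}\ll\sqrt n$. So $G$ is holomorphic and bounded by $e^{O(\sqrt n)}$ on this polydisc. Our coefficient is the sum of the Taylor coefficients of $G$ with all exponents $<s$. By Cauchy's estimate it equals $G(\vec1)+O(e^{O(\sqrt n)}q^{-s/4r})$. As $K\le n^{1/3}$ and $n^{2/3}\le y\le\eta n$, we conclude that
$$\mathcal M=G(\vec1)+O(q^{-y/2}).$$

\emph{Removing the weights.} The value $F_{\phi_j}(v)$ equals $1/p(\lambda^{(j)})$ times the indicator of $\lambda(v)=\lambda^{(j)}$, unless $v$ is divisible by a proper prime power of degree $>y$. Both quantities are always at most $n^K$. There are $O(q^{d/2})$ proper prime powers of degree $d$, and each divides $L_j(g)$ with probability at most $q^{-d}+q^{-N}$. Passing to indicators therefore costs $n^{O(K)}q^{-y/2}\ll q^{-y/3}$. The probability in Theorem \ref{thm:indep} is thus
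$$|Q|^{-1}\big(G(\vec1)+O(q^{-y/3})\big)\prod_jp(\lambda^{(j)}).$$
Comparing local factors gives $G(\vec1)/|Q|=\Sing(\vec u)$. Each factor of $G(\vec1)$ is at least $(1-r/|P|)(1-1/|P|)^{-r}$, and $q\ge48r^2$, so $G(\vec1)\gg1$. The theorem follows. \qed

\section{Cohomology of the variety of roots}\label{sec:coh}

We now prove Proposition \ref{prop:cancel}. We regard $M_N$ as an affine space, and take cohomology over $\overline{\mathbb F}_q$ with coefficients in $\Ql$, $\ell\nmid q$.

\subsection{The trace formula}
Let
$$V=\Big\{(g,x^{(1)},\dots,x^{(r)})\in M_N\times\prod_j\A^{n_j}:\ L_j(g)=\prod_{i=1}^{n_j}(T-x^{(j)}_i)\text{ for all }j\Big\}.$$
It is finite and flat over $M_N$, and carries an action of $\mathfrak G=\prod_jS_{n_j}$. For representations $\rho_j$ of $S_{n_j}$, put
$$H^i(\vec\rho)=\big(H^i_c(V)\otimes(\rho_1\boxtimes\dots\boxtimes\rho_r)\big)^{\mathfrak G}.$$
Let $\phi_j$ be the Frobenius characteristic of $\rho_j$, and put $t_i(\vec\phi)=\tr(\mathrm{Fr}\mid H^i(\vec\rho))$. Extend $t_i$ multilinearly. Then
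\begin{equation}\label{eq:trace}
\sum_{g\in M_N(\fq)}\prod_jF_{\phi_j}(L_j(g))=\sum_i(-1)^it_i(\vec\phi).
\end{equation}
It suffices to check this when each $\phi_j$ is a product of functions $\sh_d$. Then $H^i(\vec\rho)=H^i_c(Y)$, where $Y$ parametrizes $g$ together with a factorization of each $L_j(g)$ into monic factors of the prescribed degrees. In this case \eqref{eq:trace} is the Grothendieck--Lefschetz formula for $Y$.

\subsection{Betti numbers}
Wan and Zhang \cite[\S1.1]{WZ} proved that a subvariety of $\A^D$ cut out by any number of equations of degree $\le J$ has total compactly supported Betti number at most $3(24J+12)^D$. Their bounds are also combined with low degree equations for squarefree polynomials in \cite{GWX}.

\begin{lemma}\label{lem:betti}
If each $\phi_j$ is a product of at most $J$ factors $\sh_d$ or $\se_d$, where $J\ge2$, then $\sum_i\dim H^i(\vec\rho)\le3(24J+12)^{7rn}$.
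\end{lemma}

\begin{proof}
Each $\rho_j$ is induced from a product of trivial and sign characters of a Young subgroup. Let $Y$ be the corresponding variety of factorizations, and call a factor \emph{signed} if it corresponds to some $\se_d$. Let $Y^\circ\subset Y$ be the open set where each signed factor is squarefree. Then $H^i(\vec\rho)=H^i_c(Y^\circ,\mathcal L)$, where $\mathcal L$ is the rank one local system given by the sign of the monodromy on the roots of the signed factors. (At a point outside $Y^\circ$, the stabilizer contains a transposition acting by $-1$, so the stalk is zero.)

Let $\pi:\mathcal T\to Y^\circ$ be the torus whose fibre is the product of the unit groups modulo the signed factors, and let $b$ be its rank. Since $H^1_c(\Gm)$ is a line in odd degree, the K\"unneth formula gives $R^b\pi_!\Ql=\mathcal L$. The squaring map of $\mathcal T$ is finite, and acts on $R^{b+i}\pi_!\Ql$ by $2^i$. So the Leray spectral sequence degenerates, and $H^*_c(Y^\circ,\mathcal L)$ is a summand of $H^*_c(\mathcal T)$.

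To write equations for $\mathcal T$, adjoin for each signed factor $h$ five polynomials $z_1,\dots,z_5$ of degree $<\deg h$, subject to
$$z_1z_2=1+hz_3,\qquad h'z_4=1+hz_5.$$
These say that $z_1$ is a unit modulo $h$ and that $h$ is squarefree, and they determine $z_2,\dots,z_5$. Thus $\mathcal T$ is cut out by equations of degree $\le J$ in at most $7rn$ variables.
\end{proof}

\subsection{A vanishing theorem}
Let $\Gamma\subset S_{n_1}$ be generated by the transpositions $\sigma_l=(2l-1,2l)$, $1\le l\le s$. Let $\chi$ be the character of $\Gamma$ with $\chi(\sigma_l)=-1$ for all $l$.

\begin{theorem}\label{thm:vanish}
Under \eqref{eq:forms}, $\chi$ does not occur in $H_c^{2N-i}(V)$ for $i<(s-2m)/3$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:cancel}]
Say that $\phi_1^+$ has no terms of degree $<s$. For a partition $\rho\vdash n_1$, the lowest degree term of the Schur function $\mathsf s_\rho^+$ is $\mathsf s_{\bar\rho}$, where $\bar\rho$ is $\rho$ with its largest part removed. These terms are linearly independent. So $\phi_1$ involves only those $\mathsf s_\rho$ whose largest part is at most $n_1-s$.

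The conjugate of such a $\rho$ dominates $(2^s,1^{n_1-2s})$. By Young's rule, $\mathsf s_\rho$ occurs in $\se_2^s\se_1^{n_1-2s}$, which means that the corresponding irreducible representation contains $\chi$. By Theorem \ref{thm:vanish}, $t_{2N-i}(\vec\phi)=0$ for $i<(s-2m)/3$. In the remaining degrees, the Frobenius eigenvalues have modulus at most $q^{N-(s-2m)/6}$ by Deligne's theorem \cite{De}. Now apply \eqref{eq:trace} and Lemma \ref{lem:betti}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vanish}}
We ignore Tate twists. For a variety $Y$ of pure dimension $d$, let $\KK_Y$ be its dualizing complex shifted by $[-2d]$, so that $\KK_Y=\Ql$ if $Y$ is smooth. We use the following standard facts. The notation ${}^pD$ refers to the middle perverse $t$-structure.

\begin{enumerate}
\item[(a)] $\KK_Y$ lies in $D^{\ge0}$ and in ${}^pD^{\ge d}$, and $H^i(Y,\KK_Y)$ is dual to $H_c^{2d-i}(Y)$. The formation of $\KK_Y$ commutes with products and smooth pullback. The sheaf $\mathcal H^0(\KK_Y)$ is the direct image of $\Ql$ from a dense open set.
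\item[(b)] Direct image under an open immersion preserves ${}^pD^{\ge d}$. Restriction to the zero set of one function maps ${}^pD^{\ge d}$ into ${}^pD^{\ge d-1}$ \cite[\S4.1]{BBD}.
\item[(c)] Let $\Gm$ act on an affine space with positive weights, and let $X$ be a nonempty closed invariant subvariety. For an equivariant complex $\QQ$ on $X$, the restriction from $R\Gamma(X,\QQ)$ to the stalk at the origin is an isomorphism \cite{Sp}.
\item[(d)] Nearby cycles over a henselian trait commute with smooth pullback, and with external tensor products on fibre products (Gabber; see \cite[Th\'eor\`eme 4.7]{Il}).
\end{enumerate}

\emph{The degeneration.} Introduce a parameter $t$, and put
$$L_j^t(g)=B_j^t\,g+t^{n_j}C_j(T/t),\qquad B_j^t=t^{\deg B_j}B_j(T/t).$$
Then $L_j^1=L_j$ and $L_j^0(g)=T^{\deg B_j}g$. Define $\VV\to\A^1\times M_N$ in the same way as $V$, using $L^t_j$. The group $\Gm$ acts on $\VV$ with positive weights, by scaling $t$, the $x_i^{(j)}$ and the roots of $g$. This action identifies $\VV^\circ=\{t\ne0\}$ with $V\times\Gm$.

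Let $\QQ$ be the derived direct image of $\KK_{\VV^\circ}$ on $\VV$, and let $o$ be the origin. By (c), $\QQ_o=R\Gamma(V,\KK_V)\otimes R\Gamma(\Gm,\Ql)$. So $H^i(\QQ_o)$ contains the dual of $H_c^{2N-i}(V)$, compatibly with $\Gamma$.

Let $Z\subset\VV$ be cut out by the $s+1$ equations
$$t=0,\qquad x^{(1)}_{2l-1}=x^{(1)}_{2l}\quad(1\le l\le s).$$
Then $o\in Z$, and $\Gamma$ acts trivially on $Z$. Let $\RR$ be the $\chi$-isotypic summand of $\QQ|_Z$. By (a) and (b),
\begin{equation}\label{eq:depth}
\RR\in{}^pD^{\ge N-s}(Z).
\end{equation}
It suffices to prove that $\mathcal H^i(\RR)=0$ for $i<(s-2m)/3$.

Let $v\in Z$ lie over $g_0\in M_N$. Call the $l$-th pair of coordinates \emph{isolated} at $v$ if its common value is a nonzero root of $g_0$ of multiplicity exactly two. Let $\tau(v)$ be the number of isolated pairs. Let $e(v)$ be the number of roots of $g_0$, counted with multiplicity, that are zero or multiple.

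\begin{lemma}\label{lem:local}
If $r(e(v)+m)\le N$, then $H^i(\RR_v)=0$ for $i<\tau(v)$.
\end{lemma}

We postpone the proof to \S\ref{sec:local}.

\emph{The support is large.} Let $i$ be minimal with $\mathcal H^i(\RR)\ne0$, and suppose that $i<(s-2m)/3$. Let $\delta$ be the dimension of the support of this sheaf. There is a nonzero map $\mathcal H^i(\RR)[-i]\to\RR$, whose source lies in ${}^pD^{\le i+\delta}$. By \eqref{eq:depth}, $\delta\ge N-s-i$.

The map $Z\to M_N$ is finite, and the polynomials with fewer than $\delta$ distinct nonzero roots form a set of dimension $<\delta$. So there is a point $v$ with $H^i(\RR_v)\ne0$ such that $g_0$ has at least $N-s-i$ distinct nonzero roots. If $\mu_\xi$ denotes the multiplicity of $\xi$ in $g_0$, this says that
\begin{equation}\label{eq:excess}
\mu_0+\sum_{\xi\ne0,\ \mu_\xi\ge2}(\mu_\xi-1)\le s+i.
\end{equation}
Hence $e(v)+m\le2s+2i+m\le3s$, and Lemma \ref{lem:local} applies at $v$.

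\emph{Many pairs are isolated.} Let $k_\xi$ be the number of pairs with common value $\xi$. For $\xi\ne0$ we have $\mu_\xi\ge2k_\xi$. If $k_\xi\ge1$, it follows that $\mu_\xi-1\ge\frac32k_\xi$, except when $\xi$ is the value of an isolated pair, where $\mu_\xi-1=1$. Also $\mu_0\ge2k_0-m$. So \eqref{eq:excess} gives
$$s+i\ge\tau(v)+\tfrac32\big(s-\tau(v)\big)-m.$$
Thus $\tau(v)\ge s-2m-2i>i$. By Lemma \ref{lem:local}, $H^i(\RR_v)=0$, a contradiction. \qed

\subsection{Proof of Lemma \ref{lem:local}}\label{sec:local}
For a variety $X$ over the $t$-line and a point $x$ with $t=0$, the \emph{Milnor fibre} is the geometric generic fibre of the strict localization of $X$ at $x$. Write $\Psi(X,x)$ for its cohomology with coefficients in $\KK_X$. This is the stalk at $x$ of the nearby cycles, and it lies in degrees $\ge0$. The complex $\QQ_v$ is obtained from $\Psi(\VV,v)$ by taking derived invariants under the inertia group at $t=0$.

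Number the isolated pairs $1,\dots,\tau$, and let $\xi_1,\dots,\xi_\tau$ be their values. It suffices to show that the part of $\Psi(\VV,v)$ on which $\sigma_1,\dots,\sigma_\tau$ all act by $-1$ lies in degrees $\ge\tau$.

\emph{A product decomposition.} For $1\le l\le\tau$, let the $l$-th \emph{cluster} consist of those coordinates $x_i^{(j)}$ that equal $\xi_l$ at $v$. There are two for each $j$. Let the $0$-th cluster consist of the coordinates that equal zero or another multiple root of $g_0$. The clusters contain at most $r(e(v)+m)\le N$ coordinates in all.

For $0\le l\le\tau$, let $h_{j,l}=\prod(T-x_i^{(j)})$, the product being over the coordinates of $x^{(j)}$ in the $l$-th cluster, and put $h_l=\prod_jh_{j,l}$. Let $\VV_l$ parametrize $t$, the coordinates of the $l$-th cluster, and a polynomial $\bar g$ of degree $<\deg h_l$, subject to
$$h_{j,l}\mid L^t_j(\bar g)\qquad(1\le j\le r).$$
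Taking the remainders of $g$ modulo the $h_l$ defines a map
\begin{equation}\label{eq:product}
\VV\longrightarrow\VV_0\times_{\A^1}\dots\times_{\A^1}\VV_\tau,\qquad v\longmapsto(v_0,\dots,v_\tau).
\end{equation}
This map is smooth at $v$. To see this, note that the $h_l$ are pairwise coprime near $v$, and factor the map in two steps. The first forgets the coordinates outside the clusters. These are simple roots, so this step is \'etale at $v$. The second replaces $g$ by its remainders. Since $\sum_l\deg h_l\le N$, it is an affine space bundle by the Chinese remainder theorem.

Define $U_l$ like $\VV_l$, but with $g\in M_N$ in place of $\bar g$. It is an affine space bundle over $\VV_l$. Let $\tilde v_l$ be its point over $v_l$ with $g=g_0$. At this point each $h_{j,l}$ is coprime to its cofactor in $L^0_j(g_0)$. By Hensel's lemma, near $\tilde v_l$ the variety $U_l$ is finite and flat over a variety that is \'etale over $\A^1\times M_N$; the finite map forgets the ordering of the roots of each $h_{j,l}$. In particular $U_l$ and $\VV_l$ are of pure dimension near these points. By (a) and (d),
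$$\Psi(\VV,v)\cong\bigotimes_{l=0}^\tau\Psi(\VV_l,v_l)\cong\bigotimes_{l=0}^\tau\Psi(U_l,\tilde v_l).$$
For $l\ge1$, $\sigma_l$ acts through the $l$-th factor, because it does so in \eqref{eq:product}. We shall show that $\sigma_l$ acts trivially on $H^0(\Psi(U_l,\tilde v_l))$. Then the $(-1)$-part of each of these $\tau$ factors lies in degrees $\ge1$, and the lemma follows.

\emph{One double root.} Fix $l\ge1$, and let $Y$ be the Milnor fibre of $U_l$ at $\tilde v_l$. It is a finite flat cover of the Milnor fibre of $\A^1\times M_N$ at $(0,g_0)$, which is irreducible. The abelian group $S_2^r$ acts transitively on the geometric fibres of this cover, and hence on the irreducible components of $Y$. By (a), $H^0(\Psi(U_l,\tilde v_l))$ embeds equivariantly in the space of functions on these components. So it suffices to show that $\sigma_l$ fixes one component.

Let $W$ parametrize the tuples $(t,g,x,x')$ with
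$$(T-x)(T-x')\mid L_1^t(g),\qquad B_1^t(x)B_1^t(x')\ne0.$$
It is an affine space bundle over an open subset of $(t,x,x')$-space. So $W$ is smooth over the $t$-line, and its diagonal $W'=\{x=x'\}$ is irreducible and dominates the $t$-line. As $\xi_l\ne0$, the natural map $U_l\to W$ is defined near $\tilde v_l$. It is flat there, and sends $\tilde v_l$ into $W'$.

We claim that $L_2^t(g),\dots,L_r^t(g)$ are squarefree at the generic point of $W'$. Take $t=1$, and a value $x$ that is not a root of $B_1\prod_{j\ge2}(B_1C_j-B_jC_1)$. The polynomials $g$ with $(T-x)^2\mid L_1(g)$ form an affine space of dimension $N-2$. For such $g$ and $j\ge2$, any root $\xi$ of $L_j(g)$ differs from $x$, and has $B_j(\xi)\ne0$ because $\gcd(B_j,C_j)=1$. Since $N\ge4$, a double root at a given such $\xi$ imposes two further independent linear conditions on $g$. As $\xi$ varies, these $g$ fill a set of dimension $\le N-3$. This proves the claim.

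By flatness, the generic point of $W'$ lifts to a point of $Y$. This point is fixed by $\sigma_l$. By the claim, $U_l\to W$ is \'etale there, so $Y$ is normal there. The point therefore lies on a unique irreducible component of $Y$, and this component is fixed by $\sigma_l$. \qed

\end{document}
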